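\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{quest}{Question}
\newenvironment{restate}[2]{\par\medskip\noindent\textbf{#1 #2.}\ \itshape}{\par\medskip}
\newcommand{\prf}{\noindent\textbf{Proof:}\ }
\newcommand{\prfof}[1]{\noindent\textbf{Proof of #1:}\ }

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\gK}{\mathbf{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spin}{\operatorname{Spin}}

\begin{document}

\title{Flat bundles on homology 4-spheres: An application of virtual domination to algebraic $K$-theory}
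\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every element of the algebraic $K$-group $K_4(R)$ of every ring $R$ is represented by a flat bundle on a smooth homology $4$-sphere. This is the dimension left out by the work of Hausmann and Vogel.

A single homology sphere $N$ serves for all rings and all elements. It is aspherical, and it is assembled from a hyperbolic link complement and a Brieskorn sphere.

The underlying geometric theorem says that a closed oriented $4$-manifold receives a map of degree one from a finite covering of $N$ if and only if it is spin.

In the last section, we also construct a surface bundle over $N$ whose second Morita-Miller-Mumford class is nonzero.
\end{abstract}

\tableofcontents

\section{Introduction}

Quillen defined the higher algebraic $K$-groups of a ring $R$ by $K_n(R)=\pi_n(B\GL(R)^+)$. Maps into $B\GL(R)$ are flat bundles, but a simply connected sphere carries only trivial ones. Hence the definition gives no geometric picture of an element of $K_n(R)$.

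Homology spheres supply such a picture. Let $\Sigma$ be a closed oriented manifold with the integral homology of $S^n$, $n\geq 3$, and let $\rho:\pi_1(\Sigma)\to\GL(R)$ be a representation. The plus construction turns $\Sigma$ into $S^n$, and it turns the classifying map of $\rho$ into an element
\[
[\Sigma,\rho]\in K_n(R).
\]
Hausmann and Vogel (\cite{Ha}, \cite{HV}) proved that every element of $K_n(R)$ has this form if $n\geq5$, and the same is true for $n=3$. The three-dimensional description is useful for computations. Jones and Westbury \cite{JW} represented the torsion of $K_3(\mathbb{C})$ by Seifert spheres, and Ebert \cite[Chapter 8]{Eb} used the Poincar\'e sphere to construct elements in the third homotopy group of the plus construction of the mapping class group.

In dimension four, it is still easy to find a manifold with a flat bundle which carries a given class. To turn it into a homology sphere, one would like to remove its second homology by surgery on embedded $2$-spheres, and the methods that provide such spheres fail in this dimension.

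\begin{quest}
Is every element of $K_4(R)$ of the form $[\Sigma,\rho]$ for a homology $4$-sphere $\Sigma$?
\end{quest}

We know of no earlier answer, even if $\Sigma$ is allowed to be a topological manifold. We show that the answer is yes, in the smooth category. We do not remove any homology. Instead, we realize the given class on a \emph{finite covering} of a homology sphere, which may have large Betti numbers, and take the direct image of the flat bundle.

This leads to the theory of virtual domination. Gaifullin \cite{Ga1} constructed manifolds in each dimension whose finite coverings map with nonzero degree onto every closed oriented manifold of that dimension, and he looked for examples with small Betti numbers in \cite{Ga2}. In dimension three, Sun \cite{Su} showed that every closed oriented hyperbolic manifold has this property, and Liu and Sun \cite{LS} achieved degree one. We need a homology $4$-sphere with this property. We also need degree one, since otherwise we would obtain only a multiple of the given class.

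\paragraph*{Section \ref{generalities}:}
We recall the $K$-theory class of a flat bundle and its behavior under direct images. This reduces the question to a statement about spin $4$-manifolds.

\paragraph*{Section \ref{sphere}:}
We construct the homology sphere $N$. We start from the hyperbolic complement $X$ of five tori in $S^4$ found by Ivan\v{s}i\'c \cite{Iv}. Ratcliffe and Tschantz \cite{RT2} obtained aspherical homology spheres from $X$ by Dehn filling. We close the cusps in a different way, so that no finite covering of $X$ is lost.

\begin{restate}{Proposition}{\ref{extend}}
Every connected finite covering space of $X$ is an open subset of a connected finite covering space of $N$.
\end{restate}

\paragraph*{Section \ref{walls}:}
We find a finite covering of $X$ with four closed totally geodesic hypersurfaces that have exactly one common point. This is the configuration used by Charney and Davis \cite{CD} for strict hyperbolization. We need it inside a prescribed lattice, and we need wide collars. Millson's congruence method \cite{Ms} provides the collars, and the separability theorem of Agol, Long and Reid \cite{ALR} removes the superfluous intersections.

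\paragraph*{Section \ref{domination}:}
Here we prove the main geometric result.

\begin{restate}{Theorem}{\ref{main}}
Let $M$ be a closed connected oriented smooth $4$-manifold. There is a connected finite covering $\tilde N\to N$ with a map $\tilde N\to M$ of degree one if and only if $M$ is spin.
\end{restate}

The spin structure gives an immersion of the punctured manifold into $\bR^4$, and thus a decomposition into Euclidean cubes. We replace the faces of these cubes by parts of the four hypersurfaces and embed the resulting complex into a finite covering of $X$. As in \cite{Su} and \cite{LS}, the map is obtained by collapsing everything outside a neighborhood of the complex.

\paragraph*{Section \ref{applications}:}
We answer the question.

\begin{restate}{Theorem}{\ref{kfour}}
For every ring $R$ and every $\alpha\in K_4(R)$, there is a representation $\rho:\pi_1(N)\to\GL(R)$ with $[N,\rho]=\alpha$.
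\end{restate}

We also give an application to surface bundles (Theorem \ref{surface}). Our argument uses direct sums, and it does not treat the plus construction of an arbitrary space; see \ref{remarks}.

Appendix \ref{appendix} contains the proof of the embedding result used in Sections \ref{walls} and \ref{domination}.

\paragraph*{Remark on the notations:}
Rings are associative with unit. Manifolds are smooth, and coverings of oriented manifolds carry the induced orientation. The symbols which keep their meaning throughout are collected in Appendix \ref{notations}.

\section{Generalities on flat bundles and $K$-theory}\label{generalities}

\subsection{The class of a flat bundle}

The block sum of matrices makes $\coprod_{n\geq0}B\GL_n(R)$ an $E_\infty$-space. Let $\gK$ be the associated connective spectrum. Then $\Omega^\infty\gK\simeq\bZ\times B\GL(R)^+$; see \cite{May}, \cite{Ad}. A \emph{flat bundle} of rank $n$ is a local system with fiber $R^n$ and structural group $\GL_n(R)$. A flat bundle $E$ on a finite complex $B$ has a class $[E]\in\gK^0(B)$, and $[E]-n$ is the composition $B\to B\GL(R)\to B\GL(R)^+$.

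Let $\Sigma$ be an oriented homology $4$-sphere and let $c:\Sigma\to S^4$ have degree one. The map $c$ is a model for the plus construction of $\Sigma$. Since it is a homology equivalence, it gives an isomorphism
\begin{equation}\label{split}
\mathbf{E}^0(\Sigma)\cong\mathbf{E}^0(S^4)=\pi_0(\mathbf{E})\oplus\pi_4(\mathbf{E})
\end{equation}
for every spectrum $\mathbf{E}$. If $E$ is the flat bundle with holonomy $\rho:\pi_1(\Sigma)\to\GL_n(R)$, then $[\Sigma,\rho]\in K_4(R)$ is characterized by
\[
[E]=n+c^*[\Sigma,\rho].
\]

\subsection{Direct images}

Let $\pi:\tilde B\to B$ be a covering with $d$ sheets and let $E$ be a flat bundle of rank $n$ on $\tilde B$. The direct image $\pi_*E$ is the flat bundle of rank $nd$ whose fiber at $b$ is the sum of the fibers of $E$ over $\pi^{-1}(b)$. There is a stable transfer map $t:\Sigma^\infty B_+\to\Sigma^\infty\tilde B_+$, which induces the usual transfer in homology, and
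\begin{equation}\label{transfer}
[\pi_*E]=t^*[E]\in\gK^0(B).
\end{equation}
Indeed, the transfer in a cohomology theory is given by the $E_\infty$-structure of its infinite loop space (\cite{KP}, \cite[Chapter 4]{Ad}). The group completion map preserves this structure \cite{May}, and on $\coprod B\GL_n(R)$ the structure is given by the homomorphisms $\GL_n(R)\wr\mathfrak{S}_d\to\GL_{nd}(R)$.

\begin{lem}\label{push}
Let $\pi:\tilde\Sigma\to\Sigma$ be a finite covering of an oriented homology $4$-sphere and let $\alpha\in K_4(R)$. Let $E$ be a flat bundle of rank $n$ on $\tilde\Sigma$ with $[E]=n+u^*\alpha$, where $u:\tilde\Sigma\to S^4$ has degree one. Then the holonomy $\rho$ of $\pi_*E$ satisfies $[\Sigma,\rho]=\alpha$.
\end{lem}

\prf By (\ref{transfer}), $[\pi_*E]=t^*(n)+t^*u^*\alpha$. The class $t^*(n)$ comes from the stable cohomotopy of $\Sigma$ under the unit map of $\gK$. The fourth stable stem is zero, so by (\ref{split}) this class is the constant $nd$.

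Stable maps from the $4$-dimensional complex $\Sigma_+$ to $S^4$ are classified by their degree. Since $t_*[\Sigma]=[\tilde\Sigma]$, the stable map $u\circ t$ has degree one and agrees with $c$. Hence $[\pi_*E]=nd+c^*\alpha$.\qed

\subsection{Spin manifolds carrying a given class}

\begin{lem}\label{spinrep}
For each $\alpha\in K_4(R)$, there are a closed connected spin $4$-manifold $M$, a map $u:M\to S^4$ of degree one and a flat bundle $E$ of some rank $n$ on $M$ with $[E]=n+u^*\alpha$.
\end{lem}

\prf Let $L$ be the homotopy pullback of $\alpha:S^4\to B\GL(R)^+$ and $B\GL(R)\to B\GL(R)^+$. The second map has an acyclic homotopy fiber. Therefore $L\to S^4$ is a homology equivalence, and $\Omega_4^{\Spin}(L)\to\Omega_4^{\Spin}(S^4)$ is an isomorphism.

Choose $M\to L$ representing the preimage of the identity of $S^4$. As $L$ is connected, we can make $M$ connected by connected sums. The composition $u:M\to S^4$ has degree one. The composition $M\to B\GL(R)$ factors through some $B\GL_n(R)$ and defines $E$.\qed

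\section{The homology sphere}\label{sphere}

\subsection{A hyperbolic link complement}

We use the hyperboloid model of $\bH^4$ for the form $\langle x,x\rangle=x_1^2+\dots+x_4^2-x_5^2$. Let $O^+(4,1;\bZ)$ be the group of integral isometries which preserve the upper sheet. We quote two results.

\begin{thm}[\cite{Iv}, \cite{RT1}]\label{link}
There is a torsionfree subgroup $\Gamma\subset O^+(4,1;\bZ)$ of finite index with the following properties.
\begin{enumerate}
\item The manifold $X=\bH^4/\Gamma$ is orientable, and it is the interior of a compact manifold $\bar X$ whose boundary consists of five $3$-tori.
\item Five copies of $T^2\times D^2$ can be glued to $\bar X$ so that the result is homeomorphic to $S^4$.
\item $\Gamma$ lies in the reflection group of a right-angled polytope of finite volume in $\bH^4$.
\end{enumerate}
\end{thm}

The manifold $X$ is the orientation covering of the manifold number 1011 of \cite{RT1}. The reflection group is the congruence subgroup of level two of $O^+(4,1;\bZ)$.

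\begin{thm}[{\cite[Theorem 3.1]{ALR}}]\label{separable}
In the reflection group of a right-angled hyperbolic polytope of finite volume, every finitely generated geometrically finite subgroup is an intersection of subgroups of finite index.
\end{thm}

\subsection{Closing the cusps}

Let $Y$ be the Brieskorn homology $3$-sphere $\Sigma(2,3,7)$. Its fundamental group $G$ is a central extension of the hyperbolic $(2,3,7)$ triangle group by an infinite cyclic group. The latter is generated by the class $h$ of a regular Seifert fiber.

Let $Q\subset Y$ be the exterior of a regular fiber, and let $a,\ell\in\pi_1(\partial Q)$ be the meridian and the longitude. Then $a$ generates $H_1(Q)\cong\bZ$ and $\ell$ is zero in $H_1(Q)$. In $G$, the element $a$ becomes trivial and $\ell$ becomes $h$. We identify $\partial Q$ with $\partial(S^1\times D^2)$ so that $a$ corresponds to $S^1$ and $\ell$ to $\partial D^2$.

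\begin{defn}
The manifold $N$ is obtained from the closed manifold in Theorem \ref{link} by replacing each of the five copies of $S^1\times(S^1\times D^2)$ by $S^1\times Q$. We fix an orientation of $N$.
\end{defn}

\begin{prop}
$N$ is a smooth aspherical homology $4$-sphere.
\end{prop}

\prf As for any knot exterior in a homology sphere, the identification of the boundaries extends to a homology equivalence $Q\to S^1\times D^2$. By the Mayer-Vietoris sequence, the resulting map $N\to S^4$ is a homology equivalence.

The manifold $Q$ is Seifert fibered over a disc with three cone points. Thus $S^1\times Q$, like $\bar X$, is aspherical with $\pi_1$-injective boundary components. A union of such manifolds along their boundaries is aspherical.\qed

\subsection{Extension of coverings}

\begin{prop}\label{extend}
Every connected finite covering space of $X$ is an open subset of a connected finite covering space of $N$.
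\end{prop}

The proof needs a lemma on the group $G$.

\begin{lem}\label{character}
For each $n\geq1$, there are a subgroup $G'\subset G$ of finite index containing $h$ and a homomorphism $\chi:G'\to\bZ/n$ with $\chi(h)=1$.
\end{lem}

\prf The triangle group contains the group of a closed orientable surface with finite index. Pass to a further subgroup of index $n$ and let $G'$ be its preimage in $G$. Then $G'$ is the fundamental group of a circle bundle over a surface whose Euler number $e$ is divisible by $n$. Its abelianization has a direct summand $\bZ/e$ generated by $h$.\qed

\medskip
\prfof{Proposition \ref{extend}} A finite covering of $X$ extends to $\bar X$. Let $\Omega$ be its fiber. The group of each boundary torus has a basis $a,\ell,b$, where $b$ belongs to the first factor of $S^1\times Q$, and it acts on $\Omega$. Choose $n$ so that $\ell^n$ acts trivially for all five tori. Take $G'$ and $\chi$ from Lemma \ref{character}, and put $k=[G:G']$.

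Fix one of the tori. Let $g\in G'$ act on $\Omega$ by $\ell^{\chi(g)}$, and form the finite $G$-set
\[
\Omega'=G\times_{G'}\Omega .
\]
The actions of $a$ and $b$ on $\Omega$ commute with $G'$, so $\Omega'$ is a $G\times\bZ^2$-set. Since $h$ is central, it acts by $[g,\omega]\mapsto[g,\ell\omega]$.

The inclusion $Q\subset Y$ and the abelianization define a homomorphism
\[
\pi_1(S^1\times Q)\to G\times H_1(S^1\times Q)=G\times\bZ^2 .
\]
It sends $\ell$ to $(h,0)$, $a$ to $(1,a)$ and $b$ to $(1,b)$. Hence $\Omega'$ defines a covering of $S^1\times Q$ whose restriction to the boundary is the disjoint union of $k$ copies of the given covering.

It follows that the disjoint union of $k$ copies of the covering of $\bar X$ extends over $N$. Take a component of the extension.\qed

\section{Hypersurfaces in coverings of the link complement}\label{walls}

\subsection{Wall complexes}

Let $\Gamma_0\subset\Gamma$ be a subgroup of finite index and let $X_0=\bH^4/\Gamma_0$.

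\begin{defn}
A $\Gamma_0$-invariant set $\cH$ of hyperplanes in $\bH^4$ is \emph{$D$-wide} if any two distinct members are either orthogonal or at distance at least $D$. Its members are called \emph{walls}. A \emph{cell} is a nonempty intersection of a family of walls and closed half-spaces bounded by walls.
\end{defn}

\begin{defn}
A \emph{wall complex} is a compact connected Hausdorff space $Z$ with a locally injective continuous map $p:Z\to X_0$, such that $Z$ is a finite union of closed subspaces of the following kind, called \emph{pieces}. Each piece is a quotient $A/H$ of a cell $A$ by a subgroup $H\subset\Gamma_0$ preserving $A$, and $p$ restricts to the natural map $A/H\to X_0$.
\end{defn}

Near any point, $p$ identifies $Z$ with a finite union of convex sets through a common point. Thus $Z$ is locally contractible and has a universal covering $\tilde Z$. A lift $\delta:\tilde Z\to\bH^4$ of $p$ is called a \emph{developing map}. It is equivariant for a homomorphism $\pi_1(Z)\to\Gamma_0$, whose image is the \emph{holonomy group}. For each subgroup $\Gamma'\subset\Gamma_0$ containing the holonomy group, $\delta$ induces a map $Z\to\bH^4/\Gamma'$.

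\begin{prop}\label{embed}
There is a number $D>0$, independent of $\Gamma_0$, with the following property. Let $\cH$ be $D$-wide and let $Z$ be a wall complex with a developing map. Then there is a subgroup $\Gamma'\subset\Gamma_0$ of finite index which contains the holonomy group and for which $Z\to\bH^4/\Gamma'$ is injective.
\end{prop}

No convexity of $Z$ is assumed. The proof is given in Appendix \ref{appendix}. From now on, $D$ denotes this number.

\subsection{An arithmetic example}

The vectors
\begin{align*}
e_1&=(2,1,1,1,0), & e_2&=(-1,2,1,-1,0),\\
e_3&=(-1,-1,2,1,0), & e_4&=(-1,1,-1,2,0)
\end{align*}
are pairwise orthogonal and satisfy $\langle e_i,e_i\rangle=7$. The form on the orthogonal complement of $e_i$ in $\bQ^5$ is equivalent to $7(x^2+y^2+z^2)-t^2$. It is anisotropic, because $7$ is not a sum of three rational squares. Let $P_i\subset\bH^4$ be the hyperplane orthogonal to $e_i$.

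Fix an integer $m\geq3$ with $m-1\geq\cosh D$, and put
\[
\Gamma_0=\{\gamma\in\Gamma\mid\gamma\equiv1 \bmod 7m\},\qquad
\cH=\{\gamma P_i\mid\gamma\in\Gamma_0,\ 1\leq i\leq4\}.
\]

\begin{lem}
The set $\cH$ is $D$-wide.
\end{lem}

\prf It is enough to compare $\gamma P_i$ with $P_j$. The product of their unit normal vectors is $s=\langle\gamma e_i,e_j\rangle/7$. This is an integer congruent to the Kronecker symbol $\delta_{ij}$ modulo $m$.

If $s\neq\delta_{ij}$, then $|s|\geq m-1$, and the distance of the hyperplanes is $\operatorname{arcosh}|s|\geq D$. If $i\neq j$ and $s=0$, they are orthogonal. If $i=j$ and $s=1$, then $\gamma e_i-e_i$ is a rational isotropic vector orthogonal to $e_i$. It must vanish, and the hyperplanes coincide.\qed

\medskip
For $I\subset\{1,2,3,4\}$, put
\[
P_I=\bigcap_{i\in I}P_i,\qquad \Gamma_I=\{\gamma\in\Gamma_0\mid\gamma e_i=e_i\text{ for all }i\in I\}.
\]
In particular, $P_\emptyset=\bH^4$ and $\Gamma_\emptyset=\Gamma_0$. If $I\neq\emptyset$, then $\Gamma_I$ is an arithmetic subgroup of the orthogonal group of an anisotropic form. By the compactness criterion \cite{BHC}, $P_I/\Gamma_I$ is compact.

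\subsection{Four hypersurfaces with one common point}

\begin{prop}\label{four}
There is a subgroup $\Delta\subset\Gamma_0$ of finite index such that the images $Y_1,\dots,Y_4$ of $P_1,\dots,P_4$ in $X'=\bH^4/\Delta$ are compact embedded two-sided hypersurfaces. They have exactly one common point $y$, at which they meet orthogonally.
\end{prop}

\prf We construct subgroups $\Delta_I\subset\Gamma_I$ of finite index by descending induction on the size of $I$. With $Y_I=P_I/\Delta_I$, we require for all $J,J'\supset I$:
\begin{enumerate}
\item[(a)] $\Delta_J\subset\Delta_I$, and the natural map $Y_J\to Y_I$ is an embedding;
\item[(b)] $Y_J\cap Y_{J'}=Y_{J\cup J'}$ inside $Y_I$.
\end{enumerate}
For $I=\{1,2,3,4\}$, the space $P_I$ is a point $o$ and $\Gamma_I$ is trivial. We write $y$ for the only point of $Y_I$.

Now let $I$ be a proper subset, and assume that $\Delta_J$ has been constructed for all $J\supsetneq I$. Glue the compact manifolds $Y_J$, $J\supsetneq I$, along the embeddings in (a), and call the result $\cY$. By (b), each point of $Y_J$ lies in a unique smallest $Y_{J'}$. Hence each $Y_J$ embeds into $\cY$, and $Y_J\cap Y_{J'}=Y_{J\cup J'}$ in $\cY$. The space $\cY$ is connected, since all $Y_J$ contain $y$.

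The natural maps $Y_J\to X_0$ define a map $\cY\to X_0$. We check that it is locally injective. Let $z\in\cY$, let $J$ be the largest set with $z\in Y_J$, and choose a lift $\tilde z\in P_J$. A neighborhood of $z$ is the union of small balls in the manifolds $Y_{J'}$ with $I\subsetneq J'\subset J$. By (a) and (b), these balls intersect in the same way as the balls around $\tilde z$ in the subspaces $P_{J'}$. So the neighborhood is mapped injectively, and $\cY$ is a wall complex with pieces $Y_J$.

Choose the developing map which sends a lift of $y$ to $o$. The holonomy group contains every $\Delta_J$ with $J\supsetneq I$. Let $\Gamma'$ be the subgroup given by Proposition \ref{embed}, and put $\Delta_I=\Gamma'\cap\Gamma_I$. The injective map $\cY\to\bH^4/\Gamma'$ is the natural map on each $Y_J$, so it factors through $Y_I=P_I/\Delta_I$. Therefore $\cY\to Y_I$ is injective, which gives (a) and (b) for $I$.

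Finally, take $\Delta=\Delta_\emptyset$ and $Y_i=Y_{\{i\}}$. The hypersurface $Y_i$ is two-sided because $\Delta_{\{i\}}$ fixes $e_i$.\qed

\medskip
Choose a closed tubular neighborhood $Y_i\times[-1,1]$ of $Y_i$ in $X'$. Choose a smooth nondecreasing function $\psi:[-1,1]\to[-\frac12,\frac12]$ with $\psi(0)=0$ and $\psi'(0)>0$ which is equal to $\pm\frac12$ near $\pm1$. Define $\phi_i:X'\to\bR/\bZ$ by $\phi_i(x,s)=\psi(s)$ on this neighborhood and by $\phi_i=\frac12$ elsewhere. We obtain a smooth map
\[
\phi=(\phi_1,\dots,\phi_4):X'\to\bR^4/\bZ^4 .
\]
A \emph{lattice cube} is a closed face, of any dimension, of the standard decomposition of $\bR^4$ into unit cubes.

\begin{lem}\label{phi}
\begin{enumerate}
\item $\phi^{-1}(0)=\{y\}$, and $\phi$ is a local diffeomorphism at $y$.
\item The set of points where some $\phi_i$ vanishes is compact.
\item Let $\tilde\phi:\bH^4\to\bR^4$ be a lift of $\phi$ and let $\tau$ be a lattice cube. Then $\tilde\phi^{-1}(\tau)$ is a locally finite disjoint union of cells.
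\end{enumerate}
\end{lem}

\prf The first two statements hold because $\phi_i^{-1}(0)=Y_i$ and $0$ is a regular value of $\phi_i$.

The set $\tilde\phi_i^{-1}(\bZ)$ is the preimage of $Y_i$, a locally finite disjoint union of walls. On each complementary region, $\tilde\phi_i$ takes values in one interval $(k,k+1)$, and $k$ changes when a wall is crossed. Thus $\tilde\phi_i^{-1}(k)$ is a union of walls, and $\tilde\phi_i^{-1}([k,k+1])$ is a disjoint union of closures of complementary regions. Both are locally finite disjoint unions of cells. The set $\tilde\phi^{-1}(\tau)$ is an intersection of four sets of this kind.\qed

\section{Spin manifolds and maps of degree one}\label{domination}

\subsection{The statement}

\begin{thm}\label{main}
Let $M$ be a closed connected oriented smooth $4$-manifold. There is a connected finite covering $\tilde N\to N$ with a map $\tilde N\to M$ of degree one if and only if $M$ is spin.
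\end{thm}

The necessity of the condition is elementary. Since $H^2(N;\bF_2)=0$, the manifold $N$ and all its coverings are spin. If $f:\tilde N\to M$ has degree one, then
\[
\langle x^2,[M]\rangle=\langle (f^*x)^2,[\tilde N]\rangle=0\qquad\text{for all }x\in H^2(M;\bF_2).
\]
By Wu's formula, $w_2(M)=0$. For the rest of this section, we assume that $M$ is spin.

\subsection{Cubes in a spin manifold}

Let $B_0\subset M$ be a closed ball with center $*$, and put $M^\circ=M\setminus\{*\}$. The manifold $M^\circ$ has the homotopy type of a $3$-complex, and $B\Spin(4)$ is $3$-connected. Hence $M^\circ$ is parallelizable. By Hirsch's theorem \cite{Hi}, an open parallelizable $4$-manifold admits an immersion
\[
\iota:M^\circ\to\bR^4 .
\]
After composing $\iota$ with a reflection if necessary, we may assume that it preserves the orientation if and only if $\phi$ does so at $y$.

Let $M_0=M\setminus\operatorname{int}B_0$. Since $M_0$ is compact, we can multiply $\iota$ by a large positive constant so that each point of $M_0$ has a neighborhood which is mapped diffeomorphically onto the ball of radius $10$ around its image. A \emph{cube in $M$} is a subset of $M^\circ$ which $\iota$ maps homeomorphically onto a $4$-dimensional lattice cube. Two such cubes coincide or have disjoint interiors.

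Finitely many cubes meet $M_0$, and they cover it. Let $C$ be their union and let $C^{(3)}$ be the union of their boundaries. If the constant is large enough, one of these cubes has a vertex $v\notin B_0$. We fix such a vertex.

\begin{lem}\label{null}
The inclusion $M\setminus C^{(3)}\to M\setminus\{v\}$ is homotopic to the constant map with value $*$.
\end{lem}

\prf The set $M\setminus C^{(3)}$ is the disjoint union of the interiors of the cubes in $C$ and of the open set $M\setminus C\subset B_0$. Contract each open cube within itself, and contract $M\setminus C$ within $B_0$. Then move the resulting finite set to $*$ along paths in the connected manifold $M\setminus\{v\}$.\qed

\subsection{Construction of the map}

Consider the fiber product
\[
\hat Z=\{(x,w)\in X'\times M^\circ\mid\phi(x)=\iota(w)\bmod\bZ^4\}
\]
with its projections $p:\hat Z\to X'$ and $q:\hat Z\to M^\circ$. Since $\iota$ is a local diffeomorphism, $\hat Z$ is a smooth $4$-manifold and $p$ is a local diffeomorphism. We orient $\hat Z$ by means of $p$.

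By Lemma \ref{phi}, $q^{-1}(v)$ consists of the single point $z_0=(y,v)$. By our choice of $\iota$, the map $q$ is an orientation-preserving local diffeomorphism at $z_0$. Let $Z$ be the component of $q^{-1}(C^{(3)})$ which contains $z_0$.

\begin{lem}\label{iswall}
The set $q^{-1}(C^{(3)})$ is compact and has finitely many components. The space $Z$, with the composition $Z\to X'\to X_0$, is a wall complex.
\end{lem}

\prf The set $q^{-1}(C^{(3)})$ is closed in the compact set $(Y_1\cup\dots\cup Y_4)\times C^{(3)}$. The map to $X_0$ is locally injective because $p$ is.

Let $\tau$ be a $3$-dimensional face of a cube in $C$. The space
\[
\check X=\{(x,\xi)\in X'\times\bR^4\mid\phi(x)=\xi\bmod\bZ^4\}
\]
is a covering of $X'$. The map $(x,w)\mapsto(x,\iota(w))$ identifies $q^{-1}(\tau)$ with the subset of $\check X$ where $\xi\in\iota(\tau)$. Each component of $\check X$ has the form $\bH^4/\Lambda$ with $\Lambda\subset\Delta$, and on it the coordinate $\xi$ is induced by a lift $\tilde\phi$.

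By Lemma \ref{phi}, each component of $q^{-1}(\tau)$ is therefore the quotient of a cell by its stabilizer in some $\Lambda$, and these components form a locally finite family. As $q^{-1}(\tau)$ is compact, there are finitely many of them. There are also finitely many faces $\tau$, and the lemma follows.\qed

\medskip
\prfof{Theorem \ref{main}} By Lemma \ref{iswall} and Proposition \ref{embed}, the map $Z\to X_0$ lifts to an injective map into a connected finite covering $X''$ of $X_0$. Since $Z$ is compact, this lift extends to a lift of $\hat Z\to X_0$ on a neighborhood of $Z$. The extension is a local diffeomorphism which is injective on the compact set $Z$. Hence it is an embedding on a smaller neighborhood.

Inside this neighborhood, choose a compact $4$-dimensional submanifold $W$ with
\[
Z\subset\operatorname{int}W,\qquad W\cap q^{-1}(C^{(3)})=Z .
\]
By Proposition \ref{extend}, $X''$ is an open subset of a connected finite covering $\tilde N$ of $N$. We can thus regard $W$ as a submanifold of $\tilde N$, and the orientations agree.

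The map $q$ sends $\partial W$ into $M\setminus C^{(3)}$. Define $f:\tilde N\to M$ as follows. On $W$, put $f=q$. On an exterior collar of $\partial W$, use the homotopy of Lemma \ref{null}. Send the rest of $\tilde N$ to $*$.

Then $f^{-1}(v)=\{z_0\}$, and $f$ is an orientation-preserving local diffeomorphism at $z_0$. So $f$ has degree one.\qed

\begin{cor}\label{cycles}
Let $T$ be a path-connected space. A class in $H_4(T;\bZ)$ is the image of the fundamental class of a connected finite covering of $N$ if and only if it lies in the image of $\Omega_4^{\Spin}(T)$. Every class has a nonzero multiple with this property.
\end{cor}

\prf A spin bordism class has a connected representative, so the first statement follows from Theorem \ref{main}. The second holds because $\Omega_4^{\Spin}(T)\to H_4(T;\bZ)$ is rationally surjective.\qed

\section{Applications}\label{applications}

\subsection{The group $K_4$}

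\begin{thm}\label{kfour}
For every ring $R$ and every $\alpha\in K_4(R)$, there is a representation $\rho:\pi_1(N)\to\GL(R)$ with $[N,\rho]=\alpha$.
\end{thm}

\prf Take $M$, $u$ and $E$ from Lemma \ref{spinrep}. By Theorem \ref{main}, there are a finite covering $\pi:\tilde N\to N$ and a map $f:\tilde N\to M$ of degree one. Then $[f^*E]=n+(u\circ f)^*\alpha$, and $u\circ f$ has degree one. By Lemma \ref{push}, the holonomy of $\pi_*f^*E$ is the desired representation.\qed

\medskip
Together with the results of Hausmann and Vogel, this shows that for every $n\geq3$, all of $K_n(R)$ is represented by flat bundles on homology $n$-spheres.

\subsection{Surface bundles}

Let $E\to B$ be an oriented surface bundle over a closed oriented $4$-manifold, and let $e$ be the Euler class of its vertical tangent bundle. The second Morita-Miller-Mumford class $\kappa_2$ satisfies $\langle\kappa_2,[B]\rangle=\langle e^3,[E]\rangle$.

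\begin{thm}\label{surface}
There is an oriented bundle of closed connected surfaces over $N$ with $\langle\kappa_2,[N]\rangle\neq0$.
\end{thm}

\prf For large genus, $\kappa_2$ is rationally nonzero on the classifying space of the group of diffeomorphisms which fix a disc pointwise (\cite{Mi}, \cite{Mo}). By Corollary \ref{cycles}, some connected finite covering $\tilde N$ of $N$ carries a smooth surface bundle $E$ with a trivial disc subbundle $\tilde N\times D^2$ and with $\langle e^3,[E]\rangle\neq0$. After passing to a further covering, we may assume that $\tilde N\to N$ is regular, with group $F$.

We now use a connected sum along a free orbit, as in \cite[Section 8.5]{Eb}. Let $F$ act freely on a closed connected oriented surface $S$, preserving the orientation. Choose a disc in $S$ whose translates are pairwise disjoint. The translates form a copy of $\tilde N\times D^2$ in the surface bundle $\tilde N\times_FS\to N$. Remove the interiors of the two copies of $\tilde N\times D^2$ and glue the boundaries by a reflection of the circle. The result is a surface bundle $E'\to N$ with connected fibers.

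Choose a connection on the vertical tangent bundle of $E$ which near $\tilde N\times D^2$ is pulled back from a surface. Its restriction to the remaining part of $E$ extends to a connection for $E'$ which, on the part coming from $S$, is locally pulled back from a surface. The third power of the Euler form vanishes wherever the connection is of this kind. Hence $\langle e^3,[E']\rangle=\langle e^3,[E]\rangle\neq0$.\qed

\subsection{Concluding remarks}\label{remarks}

Section \ref{generalities} uses only the block sum and its symmetry. Therefore Theorem \ref{kfour} holds with the same proof for the stable symplectic and split orthogonal groups of a commutative ring.

In dimensions at least five, Hausmann and Vogel also treat plus constructions of spaces which have no such sum operation. We do not prove the four-dimensional analogue of this more general statement. A covering of $N$ with a map to $B\Pi$ gives a representation of $\pi_1(N)$ in a wreath product of the group $\Pi$, and in general there is no way to return to $\Pi$ itself.

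\appendix

\section{Appendix on wall complexes}\label{appendix}

We prove Proposition \ref{embed}. It is a combination theorem in the spirit of Baker and Cooper \cite{BC}, followed by Scott's separability argument \cite{Sc}.

\subsection{Local geometry of the walls}

We use the local-to-global principle for quasi-geodesics \cite[Chapitre 3, Th\'eor\`eme 1.4]{CDP} in the following form.

\begin{thm}\label{localglobal}
There are constants $r>0$, $\lambda\geq1$ and $\epsilon\geq0$ with the following property. Let $\sigma$ be a $1$-Lipschitz map from an interval to $\bH^4$ such that $d(\sigma(s),\sigma(s'))\geq|s-s'|/9$ whenever $|s-s'|\leq r$. Then $d(\sigma(s),\sigma(s'))\geq|s-s'|/\lambda-\epsilon$ for all $s,s'$.
\end{thm}

The statement remains true if $r$ is increased, so we may assume $r>\lambda\epsilon$. We put $D=3\cdot10^5r$ and assume that $\cH$ is $D$-wide.

A family of pairwise orthogonal hyperplanes in $\bH^4$ has at most four members. The nearest point projection onto one of them is $1$-Lipschitz, and it preserves each of the others as well as their open half-spaces. Suppose that a point $x$ has distance at most $s$ from each member. Projecting $x$ onto the members one after the other, we obtain a point of their intersection at distance at most $4s$ from $x$.

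Call a closed ball \emph{centered} if every wall which meets it passes through its center.

\begin{lem}\label{centered}
Every closed ball of radius $r$ lies in a centered ball.
\end{lem}

\prf Let $x$ be the center. The walls at distance at most $10^5r$ from $x$ are pairwise orthogonal, so there are at most four. Hence there is a number $s\in\{r,10r,\dots,10^4r\}$ such that no wall has its distance from $x$ in $(s,10s]$.

The walls at distance at most $s$ from $x$ have a common point $c$ with $d(x,c)\leq4s$; if there are no such walls, take $c=x$. The ball of radius $5s$ around $c$ contains the given ball and lies within distance $9s$ of $x$. It is therefore centered.\qed

\begin{lem}\label{corner}
Let $B$ be a centered ball with center $c$, and let $A,A'$ be cells containing points $x,x'\in B$, respectively. Then $c\in A\cap A'$, and there is a point $w\in A\cap A'$ with
\[
d(x,w)+d(w,x')\leq9\,d(x,x').
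\]
\end{lem}

\prf Inside $B$, the cells $A$ and $A'$ are defined by walls through $c$ and their closed half-spaces. So both contain $c$. These walls are pairwise orthogonal.

Project $x$ successively onto those walls which meet the segment $[x,x']$, and let $w$ be the result. Then $d(x,w)\leq4\,d(x,x')$, which gives the inequality. The projections fix $c$, so $w\in B$. For each wall through $c$, either $w$ lies on the wall, or $x$, $x'$ and $w$ lie strictly on the same side of it. Hence $w\in A\cap A'$.\qed

\subsection{The developing map}

Let $Z$ be a wall complex with developing map $\delta:\tilde Z\to\bH^4$. A \emph{sheet} is a component of the preimage in $\tilde Z$ of a piece $A/H$. The map $A\to A/H\subset Z$ lifts to a map onto the sheet, and its composition with $\delta$ is the inclusion of $A$ followed by an element of $\Gamma_0$. Thus $\delta$ maps each sheet homeomorphically onto a cell. The sheets form a locally finite closed cover of $\tilde Z$.

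\begin{lem}\label{agree}
If two sheets $S,S'$ have a common point, then $(\delta|_S)^{-1}$ and $(\delta|_{S'})^{-1}$ agree on $\delta(S)\cap\delta(S')$.
\end{lem}

\prf This intersection is convex. The subset where the two maps agree is nonempty and closed, and it is open because $\delta$ is locally injective.\qed

\medskip
Give each sheet the metric of its cell, and let $d_Z$ be the resulting length metric on $\tilde Z$. By the local description of $Z$, this is a metric which induces the topology. The group $\pi_1(Z)$ acts isometrically and cocompactly, so $\tilde Z$ is a proper geodesic space. The map $\delta$ is $1$-Lipschitz.

\begin{lem}\label{bilip}
If $d_Z(z,z')\leq r$, then $d_Z(z,z')\leq9\,d(\delta z,\delta z')$.
\end{lem}

\prf By Lemma \ref{centered}, there is a centered ball $B$, with center $c$, which contains the $\delta$-image of a geodesic from $z$ to $z'$. This geodesic is covered by finitely many sheets. So there are sheets $S_0,\dots,S_k$ with $z\in S_0$ and $z'\in S_k$, all of which meet the geodesic, such that consecutive ones intersect.

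By Lemma \ref{corner}, each cell $\delta(S_j)$ contains $c$. By Lemma \ref{agree}, consecutive sheets contain the same point over $c$. Thus $S_0$ and $S_k$ have a common point. By Lemma \ref{agree} again, they contain the same point over the point $w$ which Lemma \ref{corner} provides for $\delta z$ and $\delta z'$. Therefore
\[
d_Z(z,z')\leq d(\delta z,w)+d(w,\delta z')\leq9\,d(\delta z,\delta z').
\]
\qed

\medskip
\prfof{Proposition \ref{embed}} By Lemma \ref{bilip}, Theorem \ref{localglobal} applies to the $\delta$-image of every geodesic in $\tilde Z$. Hence
\[
d(\delta z,\delta z')\geq d_Z(z,z')/\lambda-\epsilon\qquad\text{for all }z,z'\in\tilde Z .
\]
The right-hand side is positive if $d_Z(z,z')>r$. Together with Lemma \ref{bilip}, this shows that $\delta$ is an injective quasi-isometric embedding.

It follows that $\pi_1(Z)$ is mapped isomorphically onto the holonomy group $H$, and that $Z\to\bH^4/H$ is injective. The group $H$ is finitely generated and acts cocompactly on the quasiconvex set $\delta(\tilde Z)$. It is therefore convex cocompact, and in particular geometrically finite.

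Choose a compact set $K\subset\delta(\tilde Z)$ with $HK=\delta(\tilde Z)$. Only finitely many $\gamma\in\Gamma_0\setminus H$ satisfy $\gamma K\cap K\neq\emptyset$. By Theorems \ref{link} and \ref{separable}, there is a subgroup $\Gamma'\subset\Gamma_0$ of finite index which contains $H$ and none of these elements.

Suppose that $\gamma\in\Gamma'$ maps $h_1k_1$ to $h_2k_2$, where $h_i\in H$ and $k_i\in K$. Then $h_2^{-1}\gamma h_1\in\Gamma'$ maps $k_1$ to $k_2$, so it lies in $H$. Thus $\gamma\in H$, and $Z\to\bH^4/\Gamma'$ is injective.\qed

\section{List of notations}\label{notations}

\noindent
\begin{tabular}{@{}ll}
$[\Sigma,\rho]$ & the $K$-theory class of a representation on a homology sphere\\
$\gK$ & the $K$-theory spectrum of free $R$-modules\\
$X=\bH^4/\Gamma$ & the hyperbolic link complement (\ref{link})\\
$Q$ & the exterior of a regular fiber in $\Sigma(2,3,7)$\\
$N$ & the homology $4$-sphere\\
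$X_0=\bH^4/\Gamma_0$ & the covering of $X$ of level $7m$\\
$\cH$, $D$ & the set of walls and its width (\ref{embed})\\
$X'$, $Y_i$, $y$ & a covering of $X_0$, four hypersurfaces, their common point (\ref{four})\\
$\phi$ & the map $X'\to\bR^4/\bZ^4$ dual to the $Y_i$ (\ref{phi})\\
$\delta$ & a developing map
\end{tabular}

\begin{thebibliography}{99}

\bibitem{Ad} J. F. Adams, \emph{Infinite loop spaces}, Ann. of Math. Studies 90, Princeton University Press, 1978.

\bibitem{ALR} I. Agol, D. D. Long, A. W. Reid, The Bianchi groups are separable on geometrically finite subgroups, Ann. of Math. 153 (2001), 599--621.

\bibitem{BC} M. Baker, D. Cooper, A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds, J. Topol. 1 (2008), 603--642.

\bibitem{BHC} A. Borel, Harish-Chandra, Arithmetic subgroups of algebraic groups, Ann. of Math. 75 (1962), 485--535.

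\bibitem{CD} R. Charney, M. W. Davis, Strict hyperbolization, Topology 34 (1995), 329--350.

\bibitem{CDP} M. Coornaert, T. Delzant, A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{Eb} J. Ebert, \emph{Characteristic classes of spin surface bundles: Applications of the Madsen-Weiss theory}, Dissertation, Bonn, 2006.

\bibitem{Ga1} A. A. Gaifullin, Universal realisators for homology classes, Geom. Topol. 17 (2013), 1745--1772.

\bibitem{Ga2} A. A. Gaifullin, Small covers of graph-associahedra and realization of cycles, Sb. Math. 207 (2016), 1537--1561.

\bibitem{Ha} J.-C. Hausmann, Homology sphere bordism and Quillen plus construction, in: Algebraic $K$-theory (Evanston 1976), Lecture Notes in Math. 551, Springer, 1976, 170--181.

\bibitem{HV} J.-C. Hausmann, P. Vogel, The plus construction and lifting maps from high dimensional manifolds, Proc. Sympos. Pure Math. 32, Part 1, Amer. Math. Soc., 1978, 67--76.

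\bibitem{Hi} M. W. Hirsch, On imbedding differentiable manifolds in euclidean space, Ann. of Math. 73 (1961), 566--571.

\bibitem{Iv} D. Ivan\v{s}i\'c, Hyperbolic structure on a complement of tori in the 4-sphere, Adv. Geom. 4 (2004), 119--139.

\bibitem{JW} J. D. S. Jones, B. W. Westbury, Algebraic $K$-theory, homology spheres, and the $\eta$-invariant, Topology 34 (1995), 929--957.

\bibitem{KP} D. S. Kahn, S. B. Priddy, Applications of the transfer to stable homotopy theory, Bull. Amer. Math. Soc. 78 (1972), 981--987.

\bibitem{LS} Y. Liu, H. Sun, Virtual 1-domination of 3-manifolds, Compos. Math. 154 (2018), 621--639.

\bibitem{May} J. P. May, $E_\infty$ spaces, group completions, and permutative categories, in: New developments in topology, London Math. Soc. Lecture Note Ser. 11, 1974, 61--93.

\bibitem{Mi} E. Y. Miller, The homology of the mapping class group, J. Differential Geom. 24 (1986), 1--14.

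\bibitem{Ms} J. J. Millson, On the first Betti number of a constant negatively curved manifold, Ann. of Math. 104 (1976), 235--247.

\bibitem{Mo} S. Morita, Characteristic classes of surface bundles, Invent. Math. 90 (1987), 551--577.

\bibitem{RT1} J. G. Ratcliffe, S. T. Tschantz, The volume spectrum of hyperbolic 4-manifolds, Experiment. Math. 9 (2000), 101--125.

\bibitem{RT2} J. G. Ratcliffe, S. T. Tschantz, Some examples of aspherical 4-manifolds that are homology 4-spheres, Topology 44 (2005), 341--350.

\bibitem{Sc} P. Scott, Subgroups of surface groups are almost geometric, J. London Math. Soc. 17 (1978), 555--565.

\bibitem{Su} H. Sun, Virtual domination of 3-manifolds, Geom. Topol. 19 (2015), 2277--2328.

\end{thebibliography}

\end{document}
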